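\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PR}{\mathsf{Pr}}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Implosion for heat conductive gases]{Self-similar implosion for the 3-D full compressible Navier-Stokes equations with temperature-dependent viscosities and large heat conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an ideal gas in $\R^3$ whose viscosities and heat conductivity are proportional to a power $\theta^\nu$ of the temperature. For every adiabatic exponent $\gamma>1$ and every $\nu\ge0$, we prove that smooth solutions with positive density and temperature can blow up in finite time, provided that the Prandtl number is below a threshold depending only on $(\gamma,\nu)$. This includes the monatomic gas with any Chapman--Enskog exponent $\nu\ge\frac12$, for which dissipation dominates all known smooth isentropic Euler implosions. The singularity is modelled on an exact backward self-similar solution in which viscosity and heat conduction act at leading order. Conduction drains entropy from the center, where the density and the temperature tend to $+\infty$ and the entropy tends to $-\infty$. The data can be taken constant outside a ball. If $(\gamma-1)\nu<1$, they can also be taken with far field vacuum and bounded entropy.
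\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A viscous and heat conductive ideal gas in $\R^3$, with power law transport coefficients, obeys the full compressible Navier-Stokes equations (\textbf{CNS})
\begin{equation}\label{cns}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla P=\dv(\theta^\nu Q(u)),\\
&c_v\rho(\theta_t+u\cdot\nabla\theta)+P\dv u=\theta^\nu Q(u):\nabla u+\daleth\dv(\theta^\nu\nabla\theta).
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$, and
\[
P=R\rho\theta,\qquad c_v=\frac R{\gamma-1},\qquad Q(u)=\alpha(\nabla u+(\nabla u)^\top)+\beta\dv u\,\mathbb I_3 .
\]
The specific entropy is $S=c_v\ln\theta-R\ln\rho$, up to a constant. We always assume
\begin{equation}\label{par}
\gamma>1,\quad \nu\ge0,\quad \alpha>0,\quad 2\alpha+3\beta\ge0,\quad \daleth>0,
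\end{equation}
and we set
\[
\delta=(\gamma-1)\nu,\qquad \PR=\frac{R(2\alpha+\beta)}{\daleth}.
\]
Up to a factor depending on $\gamma$ and $\beta/\alpha$, $\PR$ is the Prandtl number. Replacing $\theta$ by $R\theta$ leaves $\PR$ unchanged, so we take $R=1$. The Chapman--Enskog expansion \cite{CC} gives $\nu=\frac12$ for hard spheres, $\nu=1$ for Maxwellian molecules and $\nu=\frac52$ for an ionized gas. We write $\jx=(1+|x|^2)^{1/2}$ and $|f|_\infty=\|f\|_{L^\infty}$, and $X\asymp Y$ means that $X/Y$ lies between two positive constants.

Smooth solutions of \eqref{cns} with $\rho$ and $\theta$ bounded away from zero exist for a short time \cite{Nash,Ka}, and for all time near a constant state \cite{MN}. In the presence of far field vacuum, Duan-Xin-Zhu \cite{DXZ} constructed local regular solutions with bounded entropy when $0<\delta<1$ and $\gamma+\delta\le2$. Their range contains the monatomic hard sphere law $(\gamma,\nu)=(\frac53,\frac12)$, with arbitrary $(\alpha,\beta,\daleth)$. The basic question left by these theories is whether a solution which starts with positive density and temperature can become singular. The blow-up theorems of Xin \cite{Xin} and Xin-Yan \cite{XY} do not address it, since they require vacuum regions and $\daleth=0$.

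Merle-Rapha\"el-Rodnianski-Szeftel \cite{M1,M2} found smooth self-similar implosions of the isentropic Euler equations, and showed that some of them persist under constant viscosity. This was developed by Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG}, Cao-Labora--G\'omez-Serrano--Shi--Staffilani \cite{CGSS} and Shao-Wang-Wei-Zhang \cite{SWWZ}. Two recent works are closest to ours. Gu-Huang \cite{GH} obtained implosion for \eqref{cns} with $\nu=0$, for generic $\gamma<1+2/\sqrt3$ as well as for $\gamma=\frac75,\frac53$. Chen-Liu-Zhu \cite{CLZ} treated barotropic flows with viscosities $\rho^\delta$, for $\delta$ below a threshold $\delta^*(\gamma)<\frac12$.

In all these constructions the dissipation must be asymptotically negligible. Suppose that an isentropic implosion has length scale $\ell\to0$ and speed $\ell^{-\eps}$. Then the ratio of dissipation to inertia in \eqref{cns} is
\[
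\ell^{\,(\frac{\gamma+1}{\gamma-1}-2\nu)\eps-1}.
\]
For $\gamma=\frac53$ the known profiles have $\eps<2-\sqrt3$, so this ratio tends to zero only if $\nu<1-\sqrt3/2\approx0.134$. Every Chapman--Enskog exponent is thus excluded for a monatomic gas. The non-isentropic Euler implosions of Chen-Shkoller-Vicol \cite{CSV} do not help here, because their temperature vanishes at the center.

We use a different mechanism. A large conductivity carries away the heat of compression. The gas is then nearly isothermal, and its density can grow much faster than the adiabatic law allows. This keeps the Reynolds number constant during the collapse, whatever $\gamma$ and $\nu$ are. For $\eps>0$ and $T\in\R$, set
\begin{equation}\label{scale}
r=1+\eps,\qquad k=1+(2\nu-1)\eps,\qquad \ell(t)=\big(r(T-t)\big)^{1/r}.
\end{equation}

\begin{theorem}\label{th1}
For every $\gamma>1$ and $\nu\ge0$ there is $\PR_0(\gamma,\nu)>0$ with the following property. If \eqref{par} holds and $\PR<\PR_0$, then there are $\eps\asymp\PR^{1/4}$ and smooth spherically symmetric profiles $(\rho_p,u_p,\theta_p)$ on $\R^3$ such that
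\begin{equation}\label{ss}
(\rho,u,\theta)(t,x)=\big(\ell^{-k}\rho_p,\ \ell^{-\eps}u_p,\ \ell^{-2\eps}\theta_p\big)(x/\ell)
\end{equation}
solves \eqref{cns} in $(-\infty,T)\times\R^3$. Moreover, $k>2c_v\eps$, and
\[
\rho_p(y)\asymp\jy^{-k},\qquad \theta_p(y)\asymp\jy^{-2\eps},\qquad |u_p(y)|\asymp|y|\jy^{-r}.
\]
\end{theorem}

The solution \eqref{ss} has infinite total energy. The second theorem shows that its singularity is also produced by localized data.

\begin{theorem}\label{th2}
Let the assumptions of Theorem \ref{th1} hold. Let either $\varsigma=0$, or $\delta<1$ and $0<\varsigma<2/(1-\delta)$. Then for every sufficiently small $T>0$ there are $C^\infty$ data with $\rho_0>0$, $\theta_0>0$ and
\[
(\rho_0,u_0,\theta_0)=\big(\jx^{-\varsigma},\,0,\,\jx^{-(\gamma-1)\varsigma}\big)\qquad\text{for }|x|\ge2,
\]
and a classical solution of \eqref{cns} in $[0,T)\times\R^3$ with these data, such that:
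\begin{enumerate}
\item uniformly in $t<T$, one has $|u|\le C\sqrt\theta$ and
\[
\begin{aligned}
&\rho\asymp(|x|+\ell)^{-k},&&\theta\asymp(|x|+\ell)^{-2\eps}&&\text{for }|x|\le1,\\
&\rho\asymp|x|^{-\varsigma},&&\theta\asymp|x|^{-(\gamma-1)\varsigma}&&\text{for }|x|\ge1;
\end{aligned}
\]
\item $(\ell^k\rho,\ell^\eps u,\ell^{2\eps}\theta)(t,\ell y)\to(\rho_p,u_p,\theta_p)(y)$ as $t\to T$, locally uniformly in $y$;
\item $S$ is bounded on $[0,T']\times\R^3$ for every $T'<T$, but
\[
S(t,0)=(k-2c_v\eps)\ln\ell+O(1)\to-\infty\qquad\text{as }t\to T.
\]
\end{enumerate}
In particular, $\rho$, $|u|$ and $\theta$ all become unbounded at $(T,0)$.
\end{theorem}

\begin{remark}
For $\varsigma=0$ the data equal $(1,0,1)$ outside a ball, $\rho$ and $\theta$ stay bounded away from zero, and the solution is the unique smooth one. For $\varsigma>0$ the flow has far field vacuum and bounded entropy before time $T$, as in \cite{DXZ}; in this case we prove existence only. The total energy is finite if $\gamma\varsigma>3$. For $(\gamma,\nu)=(\frac53,\frac12)$ this allows $\frac95<\varsigma<3$.
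\end{remark}

\begin{remark}
Heat conduction is essential to this singularity. If $\daleth=0$, the entropy is non-decreasing along particle paths, and Theorem \ref{th2}(3) is impossible.
\end{remark}

\begin{remark}
For the incompressible Navier-Stokes equations, backward self-similar solutions in $L^3$ are trivial \cite{NRS}. For \eqref{cns} with $\nu=0$, Germain-Iwabuchi-L\'eger \cite{GIL} excluded radial backward self-similar solutions with the parabolic scaling, under smallness or integrability assumptions. The system \eqref{cns} is invariant under the scaling in \eqref{ss} for every $\eps$. Our exponent is small, and it is selected by a nonlinear eigenvalue problem.
\end{remark}

\begin{remark}
The threshold $\PR_0$ is not explicit. Small Prandtl numbers occur in ionized gases, where the electrons carry the heat \cite{Br}. However, we do not show that the value of $\PR$ for any particular gas is admissible. In particular, the case of a neutral monatomic gas with its kinetic value $\PR\approx16/45$ remains open.
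\end{remark}

In \S2 we reduce Theorem \ref{th1} to a system of ordinary differential equations and describe the proofs. That system is solved in \S3, and Theorem \ref{th2} is proved in \S4. The appendix lists the standard facts that we use. No computer assistance is needed.

\section{Main strategy}

\subsection{A self-similar reformulation}
For a constant $a>0$ and $z=|y|$, we seek profiles of the form
\[
\rho_p=(2\alpha+\beta)a^{2\nu}N(z),\qquad u_p=U(z)\frac yz,\qquad \theta_p=a^2\Theta(z),\qquad N(0)=\Theta(0)=1 .
\]
Let $\hat\alpha=\alpha/(2\alpha+\beta)\in(0,\frac34]$, and define
\begin{equation}\label{not}
\begin{gathered}
V=z+U,\qquad w=-\frac Uz,\qquad G=U',\qquad D=G-2w,\qquad p=a^2N\Theta,\\
h=-\frac{z\Theta'}{\Theta},\qquad E=\frac{\PR\,z^2N}{\Theta^\nu},\qquad \Phi=2\hat\alpha(G^2+2w^2)+(1-2\hat\alpha)D^2 .
\end{gathered}
\end{equation}
Thus $V$ is the velocity in the similarity frame, $D=\dv u_p$, and $E$ is a local P\'eclet number. Since $\ell'=-\ell^{-\eps}$, the choice of $k$ makes all powers of $\ell$ cancel, and \eqref{ss} solves \eqref{cns} if and only if
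\begin{equation}\label{ode}
\left\{\begin{aligned}
&VN'=-(k+D)N,\\
&(\Theta^\nu D-p)'=N(VG+\eps U)-4\hat\alpha w(\Theta^\nu)',\\
&zh'=-h+(\nu+1)h^2+E\big[c_v\big((1-w)h-2\eps\big)-D\big]+\PR\,a^{-2}z^2\Phi/\Theta .
\end{aligned}\right.
\end{equation}
We record three consequences, using $zw'=-G-w$ for the last:
\begin{gather}
(z^2NV)'=(3-k)z^2N,\qquad Vp'=-p\big(k+D+(1-w)h\big),\label{mass}\\
\begin{aligned}
G'={}&\frac{N}{\Theta^\nu V}\Big[(V^2-a^2\Theta)G+\eps UV-a^2\Theta\big(k-2w+(1-w)h\big)\Big]\\
&-\frac{2(G+w)-\nu h(D+4\hat\alpha w)}{z}.
\end{aligned}\label{Geq}
\end{gather}
Theorem \ref{th1} is a consequence of the following result.

\begin{theorem}\label{thode}
If $\PR$ is small enough, depending only on $(\gamma,\nu)$, then there are $a\asymp\eps\asymp\PR^{1/4}$ and a solution of \eqref{ode} on $[0,\infty)$ such that:
\begin{enumerate}
\item $N$, $\Theta$, $w$ are smooth functions of $z^2$, with $N>0$, $\Theta>0$ and $0<w<1$;
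\item $z^kN$, $z^{2\eps}\Theta$ and $z^\eps|U|$ have positive finite limits as $z\to\infty$;
\item $(z\partial_z)^j(\ln N,\ln\Theta,\ln|U|)$ is bounded on $[1,\infty)$ for every $j\ge1$.
\end{enumerate}
\end{theorem}

\subsection{The structure of the profile}
This subsection is only a guide to \S3. Regularity at the origin leaves the two parameters $(a,\eps)$ free. At infinity, viscosity and heat conduction each produce one exponentially growing mode, and both must be removed. When $a$ is small, the solution has three layers.
\begin{itemize}
\item In the \emph{core} the pressure is negligible, and viscosity balances inertia. The function $V$ falls to zero at a finite point $z_1$.
\item In a \emph{shell} of thickness $a$ around $z_1$, the density is of size $a^{-2}$ and $V$ rises again through the speed of sound. The acceleration of the shell acts as a gravity $g=\eps z_1/a$. The viscous mode has opposite signs for small and for large $g$.
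\item In the \emph{envelope} the gas streams almost freely, with $z^2N\asymp a^{-3}V$. Its heat of compression is conducted outward and produces $h\asymp\PR\,a^{-3}$, whereas self-similarity requires $h\to2\eps$.
\end{itemize}
The two conditions are therefore $\eps\asymp a$ and $\eps\asymp\PR\,a^{-3}$. We meet them simultaneously by a shooting argument of Wa\.zewski type. The picture of a fast shell around a nearly empty core is familiar from collapsing cavities \cite{Hu}.

\subsection{Localization}
For Theorem \ref{th2} we cut off \eqref{ss} at $|x|\sim1$, show that the linearized flow has finitely many non-decaying modes, and select them by Brouwer's theorem. This scheme is due to \cite{M2}; see also \cite{BCG,CGSS}. As in \cite{CCSV}, a high power of a weight turns the outgoing property $V>0$ into damping. In our case the dissipation belongs to the linearized operator, and it controls the velocity and the temperature. Hence no repulsivity condition on the sound waves is needed.

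\section{Existence of the self-similar profile}

\subsection{Basic setting and the core}
Write $\PR=ba^4$. In the unknowns $(h,D,w,N,\Theta)$, the system \eqref{ode} consists of $\eqref{ode}_3$ and
\begin{gather*}
zD'=\Theta^{-\nu}\Big[z^2N\big((1-w)G-\eps w\big)-p\Big(\frac{k+D}{1-w}+h\Big)\Big]+\nu h(D+4\hat\alpha w),\\
zw'=-D-3w,\qquad zN'=-\frac{(k+D)N}{1-w},\qquad z\Theta'=-h\Theta .
\end{gather*}
The right hand sides are analytic in $z^2$, the unknowns and $(a,\eps,b,\hat\alpha)$, also at $a=0$. They vanish when $z=0$ and $(h,D,w,N,\Theta)=(0,-k,k/3,1,1)$. The Jacobian at this point is triangular, with diagonal
\[
-1,\quad -a^2/(1-k/3),\quad -3,\quad 0,\quad 0 .
\]
By Lemma \ref{BB}, for small $(a,\eps)$ there is a unique solution which is analytic in $z^2$ and starts from this point, and it depends analytically on the parameters. From now on we consider only this solution, continued as long as $V>0$ for $z>0$.

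For $a=\eps=0$ one has $h=0$, $\Theta=1$, and
\begin{equation}\label{core}
VN'=-(1+D)N,\qquad D'=NVG,\qquad N(0)=1,\quad D(0)=-1 .
\end{equation}

\begin{lemma}\label{Lcore}
The solution of \eqref{core} has a bounded maximal interval $[0,z_1)$, on which $w\ge\frac13$. There is $B\in(2,\infty)$ such that, as $z\to z_1$,
\[
V\to0,\qquad NV^2\to0,\qquad D\to-3-B .
\]
\end{lemma}

\begin{proof}
Put $J=NV$, so that $D'=JG$ and $J'/J=2/V-2/z$. At the origin $G=-\frac13$. As long as $G<0$, the function $D$ decreases. Hence $w=z^{-3}\int_0^zs^2|D|\,ds$ satisfies $\frac13\le w\le|D|/3$, and
\[
D\le G=D+2w\le D/3\le-\tfrac13 .
\]
These inequalities therefore hold on the whole interval, and $w$ is non-decreasing. Also $N\ge1$, so $J\ge2z/3$ by \eqref{mass}, and $|D|'\ge\frac29z|D|$. If $z_1$ were infinite, then $w$ would tend to infinity, although $w<1$. Thus $z_1<\infty$. If $V$ did not tend to zero, then $J$ and $D$ would stay bounded and the solution would extend. Hence $V\to0$, and $V'=1+2w+D$ has a limit $-B\in[-\infty,0]$.

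Suppose that $B=\infty$. Near $z_1$ we then have $V'\le-4$. This gives $J'/J\le-V'/(2V)$ and $|D'|\le CV^{-1/2}|V'|$, so $D$ is bounded, a contradiction. Thus $B<\infty$ and $V\le C(z_1-z)$. It follows that $J\to\infty$ and
\[
V''=JG-2(G+w)/z\to-\infty .
\]
So near $z_1$ we have $V\le B(z_1-z)$ and $J\ge c(z_1-z)^{-2/B}$. Since $\int J\,dz\le3\int|D'|\,dz<\infty$, we conclude that $B>2$. Finally, $(JV)'/(JV)=(2+V')/V-2/z$ and $\int dz/V=\infty$, so $JV\to0$.
\end{proof}

For a fixed small $\PR$, we now use the shooting parameters $(g,b)$ defined by
\begin{equation}\label{rect}
a=(\PR/b)^{1/4},\qquad \eps=\frac{ga}{z_1},\qquad (g,b)\in\mathcal Q=[\tfrac12,30]\times[b_1,b_2].
\end{equation}
The numbers $b_1<b_2$ will be fixed in Lemma \ref{Lheat}. Then $\PR$ is taken so small that $a$ is as small as we need, uniformly on $\mathcal Q$. In \S\S3.2--3.4, the constants $c$, $C$ and those implicit in $\asymp$ depend only on $(\gamma,\nu)$. The constants in $O(a^j)$ may also depend on $(b_1,b_2)$, and $o(1)$ refers to $a\to0$. We put
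\[
\xi=V/a .
\]

\subsection{From the core to the shell}

\begin{lemma}\label{Ltrans}
There is a constant $\xi_0>0$ such that the solution exists, with $0<w<1$, up to a point $z_2$ which depends continuously on $(g,b)$. At $z_2$,
\begin{equation}\label{entry}
\begin{gathered}
|z_2/z_1-1|\le\tfrac1{10},\qquad \xi_0\le\xi\le\tfrac14,\qquad \tfrac34\le G\le\tfrac54,\\
\tfrac72\le p\le B+3,\qquad |h|+|\Theta-1|=O(a^2).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Set $F=\Theta^\nu D-p$, $Y=NV^2$ and $\mathcal J=aNV$. Note that
\begin{equation}\label{YJ}
Y=\Theta\mathcal J^2/p,\qquad V=a\Theta\mathcal J/p .
\end{equation}
Let $\eta>0$ be a small constant. By Lemma \ref{Lcore} and continuous dependence, there is $z_0<z_1$ such that for small $a$, at $z_0$,
\[
(z_1-z_0)+V+Y+|F+3+B|\le\eta^2,\qquad p+|h|+|\Theta-1|=O(a^2),\qquad \mathcal J=O(a).
\]
Use the variable $\tau=\int_{z_0}^zdz/V$, and denote $d/d\tau$ by a dot. We follow the solution as long as $\mathcal J\le\eta$ and
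\begin{equation}\label{boot1}
|F+3+B|\le\sqrt\eta,\quad |z-z_1|+V\le\eta,\quad |h|+|\Theta-1|\le a,\quad p\le B+3 .
\end{equation}
Let $\mathfrak e$ denote any quantity bounded by $C\sqrt\eta$. For small $a$ we have $w=1+\mathfrak e$, $D=p-3-B+\mathfrak e$ and $G=p-1-B+\mathfrak e$. Hence \eqref{ode} and \eqref{mass} give
\begin{equation}\label{logi}
\begin{aligned}
\dot p/p&=B+2-p+\mathfrak e,&\qquad \dot V/V&=p-B+\mathfrak e,\\
\dot{\mathcal J}/\mathcal J&=2+\mathfrak e,&\dot Y/Y&=p+2-B+\mathfrak e,
\end{aligned}
\end{equation}
as well as
\[
|\dot F|\le C(Y+\mathcal J+V),\qquad |\dot h|+|\dot\Theta|\le CV|h|+O(a^2)(V+\mathcal J).
\]

Let $p_1=(B-2)/2>0$. By \eqref{logi}, $p$ increases while $p\le p_1$, and it does not return below $p_1$. While $p\le p_1$, we have $\dot Y\le-p_1Y/2$ and $\dot V\le-2V$. Afterwards \eqref{YJ} gives $Y\le C\mathcal J^2$ and $V\le Ca\mathcal J$. Since $\dot{\mathcal J}\ge\mathcal J$, we obtain
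\[
\int\mathcal J\,d\tau\le\eta,\qquad \sup V+\int(Y+V)\,d\tau\le C\eta^2 .
\]
Therefore $|F+3+B|\le C\eta$, $|z-z_1|+V\le C\eta^2$ and $|h|+|\Theta-1|=O(a^2)$. Also $p\le B+2+C\sqrt\eta$ by \eqref{logi}. This improves \eqref{boot1}. So the solution continues to the point $z_2$ where $\mathcal J=\eta$. This level is crossed transversally, so $z_2$ is continuous in $(g,b)$.

While $p\le p_1$, we have both $\mathcal J\le O(a)e^{3\tau}$ and $\mathcal J^2\le CY\le Ce^{-p_1\tau/2}$. Thus $\mathcal J=o(1)$ during this phase. It follows that the phase $p\ge p_1$ has a $\tau$-length which tends to infinity as $a\to0$. The first equation in \eqref{logi} then gives $p=B+2+\mathfrak e$ at $z_2$. Hence $G=1+\mathfrak e$ and $\xi=\Theta\eta/p$ there. Fixing $\eta$ small proves \eqref{entry}.
\end{proof}

\subsection{The shell}
Let $\hat g=\eps z_2/a$, so that $0.9g\le\hat g\le1.1g$. As long as $G\ge0$ we have $V'=1+G\ge1$, and $\xi$ can serve as the independent variable. We follow the solution from $z_2$ while $G\ge0$ and $\xi\le100$. If it reaches $\xi=100$ in this way, we denote that point by $z_3$.

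\begin{lemma}\label{Lshell}
In this region $p\asymp1$, $G\le C$, $|z-z_2|=O(a)$ and $|h|+|\Theta-1|=O(a^2)$. Moreover:
\begin{enumerate}
\item if $g=\frac12$, the solution reaches $z_3$, and $G>\frac12$ on $[z_2,z_3]$;
\item if $g=30$, then $G$ vanishes before $\xi=\frac12$;
\item if the solution reaches $z_3$, then $G>0$ on $[z_2,z_3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $z-z_2\le100a$, so $w=1+O(a)$ and $|U|=z_2+O(a)$. As long as $G$ and $p$ are bounded, $\eqref{ode}_3$ shows that $|h|+|\Theta-1|=O(a^2)$, and \eqref{mass}--\eqref{Geq} become
\begin{equation}\label{shell}
G_\xi=\frac{p\,\big[(\xi^2-1)G+1-\hat g\xi\big]}{\xi(1+G)}+O(a),\qquad p_\xi=\frac{p(1-G)}{\xi(1+G)}+O(a).
\end{equation}
Since $G\ge0$ and $\xi_0\le\xi\le100$, these equations give $p\asymp1$ and then $G\le C$. This justifies the assumed bounds.

(1) At $G=\frac12$ the bracket in \eqref{shell} equals $\frac12(\xi^2+1)-\hat g\xi\ge0.45\,\xi$. So this level cannot be reached from above.

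(2) Here $\hat g\ge27$. Suppose that $G>0$ for $\xi<\frac12$. At $G=2$ the bracket is at most $-\frac12$, so $G<2$. Next,
\[
(G-p)_\xi=\frac{p(\xi G-\hat g)}{1+G}+O(a)<0,
\]
so $p\ge2$ by \eqref{entry}. On $[\frac14,\frac12]$ the bracket is at most $-\hat g\xi/2$, whence $G_\xi\le-9+O(a)$. Thus $G$ drops by more than $2$ on this interval, which is a contradiction.

(3) At an interior zero of $G\ge0$ we have $G_\xi=0$, and so $\hat g\xi=1+O(a)$. Suppose that this happens for a sequence $a\to0$. A subsequence converges to a solution of \eqref{shell} without the error terms. It satisfies $G\ge0$, and $G=G_\xi=0$ at the interior point $\xi=1/\hat g$. But $G_{\xi\xi}=-p\hat g/\xi<0$ there, which is a contradiction.
\end{proof}

\subsection{The envelope}
For $z\ge z_3$ we follow the solution as long as it lies in the region
\begin{equation}\label{block}
0\le G\le\frac{2\eps|U|}{V},\qquad |h|\le\sqrt a .
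\end{equation}

\begin{lemma}\label{Lenv}
In the region \eqref{block} the solution can be continued, and $U<0$, $G\le w$, $|U|\le z_2+O(a)$. Each of the quantities
\begin{equation}\label{size}
|U|,\qquad \Theta,\qquad \frac{a^2z^2N}{\xi\,\Theta^\nu}=\frac{E}{baV}
\end{equation}
lies between $c\,\xi^{-C\sqrt a}$ and $C\xi^{C\sqrt a}$. The solution leaves the region transversally when $G=0$ or $G=2\eps|U|/V$.
\end{lemma}

\begin{proof}
We have $V'=1+G\ge1$, $V\le z$ and $\xi\ge100$. By \eqref{block} and \eqref{mass},
\[
-\frac{2\eps}V\le\frac{d\ln|U|}{dV}\le0,\qquad \Big|\frac{d\ln\Theta}{dV}\Big|\le\frac{\sqrt a}V,\qquad
\Big|\frac{d\ln(z^2NV)}{dV}-\frac{3-k}V\Big|\le\frac{Ca}{V^2}.
\]
At $z_3$ we have $|U|=z_2+O(a)$, $\Theta=1+O(a^2)$ and $z^2NV\asymp a^{-1}$. Integration gives
\[
|U|\ge(1-o(1))z_2\,\xi^{-2\eps},\qquad |\ln\Theta|\le o(1)+\sqrt a\ln\xi,\qquad z^2N\asymp a^{-2}\xi^{2-k}.
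\]
This proves the bounds on \eqref{size}, and hence the continuation. Since $0.45\le\hat g\le33$, it also gives
\[
\eps|U|V\ge40a^2\Theta,\qquad V^2\ge100a^2\Theta,\qquad \eps z/V=\eps+\eps|U|/V\le\tfrac12 .
\]
The last inequality shows that $G\le w$.

Now $|k-2w+(1-w)h|\le2$. Hence the bracket in \eqref{Geq} is at most $-\frac12\eps|U|V$ when $G=0$, and at least $\frac12\eps|U|V$ when $G=2\eps|U|/V$. In both cases the first term in \eqref{Geq} has modulus at least
\[
\frac{\eps z^2N}{2\Theta^\nu}\cdot\frac wz\ge\frac ca\cdot\frac wz,
\]
while the second is bounded by $Cw/z$. So $G'<0$ in the first case and $G'>0$ in the second. As $|U|/V$ is decreasing, both exits are transversal.
\end{proof}

\begin{lemma}\label{Lheat}
There are $0<b_1<b_2$, depending only on $(\gamma,\nu)$, such that in the region \eqref{block}:
\begin{enumerate}
\item the solution leaves the region transversally when $|h|=\sqrt a$;
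\item if $b=b_1$, then $h<\frac12\sqrt a$;
\item if $b=b_2$, then $h>-\frac12\sqrt a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last term in $\eqref{ode}_3$ is bounded by $Cba^2/\Theta$, because $G\le w$ and $zw=|U|\le C$.

If $z\le a^{-2}$, then $\xi^{C\sqrt a}=1+o(1)$. So $E\asymp baV$, $Ew\asymp ba(1-w)$ and $EG=O(a^2)$, and
\begin{equation}\label{near}
zh'=-h+(\nu+1)h^2+c_vE\big((1-w)h-2\eps\big)+2Ew+O(a^2).
\end{equation}
If $z\ge a^{-2}$, then $w\le Ca^2$ and $E\ge cba^2\xi^{5/6}\ge cba^{-1/2}$, so that
\begin{equation}\label{far}
zh'=-h+(\nu+1)h^2+E\big[c_v(h-2\eps)+O(a^2)\big].
\end{equation}
Recall that $\eps\asymp a$ and $h(z_3)=O(a^2)$.

(1) Choose $\Lambda=\Lambda(b_1)$ so large that $c_vE\ge10$ for $z\ge\Lambda/a$. For $z\le\Lambda/a$, \eqref{near} and $h^2\le a$ give $|(zh)'|\le O(a)(1+|zh|)$. By Gronwall's inequality,
\begin{equation}\label{hsmall}
h=O(a)\qquad\text{for }z\le\Lambda/a .
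\end{equation}
So $|h|=\sqrt a$ can occur only for $z>\Lambda/a$, where $w=O(a)$. At such a point \eqref{near} and \eqref{far} give $z|h|'\ge\sqrt a\,(\frac12c_vE-2)>0$.

(2) At a point where $h=\eps$, the right side of \eqref{far} is negative. The right side of \eqref{near} is at most $-\eps+Cba+O(a^2)$, which is negative if $b=b_1$ is small enough. So $h<\eps$ throughout.

(3) For $z\le4z_2$, \eqref{near} and \eqref{hsmall} give $(zh)'=2Ew+O(a^2)$. Thus, if the solution stays in the region up to $4z_2$, then $h(4z_2)\ge cba$. For $z\ge4z_2$ we have $w\le\frac13$. At a point where $h=4\eps$, the right side of \eqref{far} is positive, and that of \eqref{near} is at least $-4\eps+cba+O(a^2)$. If $b=b_2$ is large enough, it follows that $h>4\eps$ for $z\ge4z_2$. Together with \eqref{hsmall}, this proves (3).
\end{proof}

\subsection{The shooting argument}

\begin{lemma}\label{Lshoot}
For some $(g,b)\in\mathcal Q$, the solution reaches $z_3$ and satisfies \eqref{block} for all $z\ge z_3$.
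\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal C\subset\mathcal Q$ be the closed set of parameters for which the solution reaches $z_3$. Let $\mathcal O\subset\mathcal C$ be the relatively open subset of $\mathcal Q$ on which $G>0$ on $[z_2,z_3]$. For $(g,b)\in\mathcal C$, let $z_e\ge z_3$ be the first point at which one of the inequalities in \eqref{block} is an equality or fails. By assumption and by Lemmas \ref{Lenv}--\ref{Lheat}, $z_e$ is finite and continuous on $\mathcal C$. Define
\[
X_1=\min\Big\{\frac{GV}{\eps|U|}-1,\ 1\Big\},\qquad X_2=\operatorname{sgn}(h)\Big(\frac{2|h|}{\sqrt a}-1\Big)_+\qquad\text{at }z=z_e .
\]
On $\mathcal C\setminus\mathcal O$, Lemma \ref{Lshell}(3) gives $G(z_3)=0$, so that $z_e=z_3$ and $(X_1,X_2)=(-1,0)$. Hence we may extend $(X_1,X_2)$ continuously to $\mathcal Q$ by the value $(-1,0)$. By construction, $\max\{|X_1|,|X_2|\}=1$ on $\mathcal Q$.

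By Lemma \ref{Lshell}, $X_1=1$ on the side $g=\frac12$ and $X_1=-1$ on the side $g=30$. By Lemma \ref{Lheat}, $X_2\le0$ on the side $b=b_1$ and $X_2\ge0$ on the side $b=b_2$. The Poincar\'e--Miranda theorem (Lemma \ref{PM}) now gives a zero of $(X_1,X_2)$, which is a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{thode}}
Take the solution given by Lemma \ref{Lshoot}. It satisfies (1), and $a\asymp\eps\asymp\PR^{1/4}$ by \eqref{rect}. From now on the parameters are fixed, and constants may depend on them. For $z\ge z_3$ put
\[
n=\frac Gw\in[0,1],\qquad H=\frac{\Theta^\nu}{z^2N},\qquad M=\frac{a^2\Theta}{U^2},
\]
and let a dot now denote $z\partial_z$. Then $\dot U=-nU$, $\dot\Theta=-h\Theta$ and $D=(n-2)w$. The equations \eqref{Geq} and \eqref{ode} become
\begin{equation}\label{fast}
\begin{aligned}
H\dot n={}&(1-w)n-\eps-\frac{Mw}{1-w}\big(k+D+(1-w)h\big)\\
&+H\big[(n-2)(n+1)+\nu h(n-2+4\hat\alpha)\big],\\
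H\dot h={}&\PR\big[c_v\big((1-w)h-2\eps\big)-D\big]+H\Big[-h+(\nu+1)h^2+\frac{\PR\,\Phi}{Mw^2}\Big],
\end{aligned}
\end{equation}
and
\begin{equation}\label{slow}
\dot w=-(1+n)w,\qquad \dot H=\Big(\frac{k+D}{1-w}-2-\nu h\Big)H,\qquad \dot M=(2n-h)M .
\end{equation}
Here $\Phi/w^2$ is a polynomial in $n$.

By Lemma \ref{Lenv}, $w+H=O(z^{-3/4})$ and $M^{\pm1}=O(z^{1/4})$. Hence
\[
H\dot n=n-\eps+O(z^{-1/2}),\qquad H\dot h=\PR\,c_v(h-2\eps)+O(z^{-1/2}).
\]
If $|n-\eps|$ exceeded a large multiple of $z^{-1/2}$ at some point, it would increase without bound from there on. The same is true of $|h-2\eps|$. Since $n$ and $h$ are bounded, we get
\[
n=\eps+O(z^{-1/2}),\qquad h=2\eps+O(z^{-1/2}),\qquad \dot N/N=-k+O(z^{-1/2}).
\]
This proves (2). It also shows that $w\asymp H\asymp z^{-r}$ and $M\asymp1$.

Finally, let $\mathbf y=(n,h)$, and suppose that its derivatives of order less than $j$ are bounded. By \eqref{slow}, the derivatives of $(w,H,M)$ up to order $j$ are bounded, and $\dot H\to0$. Differentiating \eqref{fast} $j$ times gives
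\[
H\dot{\mathbf y}^{(j)}=\big(\operatorname{diag}(1,\PR\,c_v)+o(1)\big)\mathbf y^{(j)}+O(1)\qquad\text{as }z\to\infty .
\]
So $\mathbf y^{(j)}$ is either bounded or grows at least like $\exp(cz^r)$. The second alternative is impossible, since \eqref{fast} differentiated $j-1$ times shows that $\mathbf y^{(j)}=O(1/H)$. Induction on $j$ proves (3). Theorem \ref{thode} is proved. Theorem \ref{th1} follows, because $k>2c_v\eps$ for small $\eps$.\qed

\section{Implosion from localized data}

\subsection{Basic setting}
Fix the profile. Let $y=x/\ell$ and $s=-\ln\ell$, so that $t=0$ corresponds to a large time $s_0$. Write
\[
(\rho,u,\theta)=(\ell^{-k}\varrho,\ \ell^{-\eps}\mathsf u,\ \ell^{-2\eps}\mathsf T)(s,y),\qquad \mathcal D=\partial_s+(y+\mathsf u)\cdot\nabla .
\]
Then \eqref{cns} becomes
\begin{equation}\label{resc}
\left\{\begin{aligned}
&\mathcal D\ln\varrho+k+\dv\mathsf u=0,\\
&\mathcal D\mathsf u+\eps\mathsf u+\mathsf T\nabla\ln(\varrho\mathsf T)=\varrho^{-1}\dv(\mathsf T^\nu Q(\mathsf u)),\\
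&c_v(\mathcal D\ln\mathsf T+2\eps)+\dv\mathsf u=(\varrho\mathsf T)^{-1}\big[\mathsf T^\nu Q(\mathsf u):\nabla\mathsf u+\daleth\dv(\mathsf T^\nu\nabla\mathsf T)\big],
\end{aligned}\right.
\end{equation}
and $(\rho_p,u_p,\theta_p)$ is a stationary solution.

Let $\chi$ be a smooth cut-off with $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. We first work away from vacuum. For an integer $n\ge2$, put
\[
\rho_\infty(x)=\chi(x/n)\jx^{-\varsigma}+(1-\chi(x/n))n^{-\varsigma},\qquad \theta_\infty=\rho_\infty^{\gamma-1}.
\]
All constants below are independent of $n$ and $s_0$. With $\chi$, $\rho_\infty$ and $\theta_\infty$ evaluated at $x=\ell y$, define
\[
\bar\rho=\chi\rho_p+(1-\chi)\ell^k\rho_\infty,\qquad \bar u=\chi u_p,\qquad \bar\theta=\chi\theta_p+(1-\chi)\ell^{2\eps}\theta_\infty,\qquad \bar c=\bar\theta^{1/2}.
\]
We write $\partial^j=\jy^j\nabla^j$, and $F=O_*(F_0)$ means that $|\partial^jF|\le C_jF_0$ for all $j$. By Theorem \ref{thode}, $\bar\rho=O_*(\bar\rho)$, $\bar\theta=O_*(\bar\theta)$ and $\bar u=O_*(\bar c)$. The acoustic and the dissipative terms have the sizes
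\[
\omega=\frac{\bar c}{\jy},\qquad \K=\frac{\bar\theta^\nu}{\bar\rho\jy^2}.
\]
Let $\varkappa=\min\{\frac12,\,2-\varsigma(1-\delta)\}>0$. From \eqref{scale} we get
\[
\begin{aligned}
&\omega\asymp\K\asymp\jy^{-r}&&\text{for }|x|\le2,\\
&\omega+\K\le C\ell^r|x|^{-\varkappa},\qquad \omega^2/\K\asymp\ell^r\rho_\infty^{\gamma-\delta}\le C\ell^r&&\text{for }|x|\ge1 .
\end{aligned}
\]
Consequently,
\begin{equation}\label{wts}
\begin{gathered}
\omega+\K\le C\jy^{-\varkappa},\qquad \omega+\omega^2/\K\le C(\K+\ell^r),\qquad \K\le C(\jy^{-1}+\ell^r),\\
\omega+\K+\jy^{-r}\le C\ell^{1/2}\jy^{-\varkappa}\qquad\text{for }|x|\ge1 .
\end{gathered}
\end{equation}

Introduce the perturbation $f=(q,\zeta)$, with $\zeta=(v,\vartheta)$, by
\[
\varrho=\bar\rho e^q,\qquad \mathsf u=\bar u+\bar cv,\qquad \mathsf T=\bar\theta e^\vartheta .
\]
The operator $\partial_s+y\cdot\nabla$ annihilates functions of $x$. Hence
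\[
(\partial_s+y\cdot\nabla+k)\bar\rho=\chi\,(y\cdot\nabla+k)\rho_p=O_*(\omega\bar\rho)
\]
by the stationary equations. Similarly, $(\partial_s+y\cdot\nabla+\eps)(\bar u,\bar c)=O_*(\omega\bar c)$. Substituting into \eqref{resc}, and dividing the second equation by $\bar c$, we obtain
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\mathcal Dq+\bar c\dv v=\omega\,\mathcal G_0(v),\\
&\mathcal D\zeta+(\bar ce^\vartheta\nabla q,0)-\K\jy^2e^{\nu\vartheta-q}\,\mathbb L\zeta=\omega\,\mathcal G_1(f,\partial\zeta)+\K\,\mathcal G_2(f,\partial\zeta),
\end{aligned}\right.
\end{equation}
where
\[
\mathbb L\zeta=\big(\alpha\triangle v+(\alpha+\beta)\nabla\dv v,\ c_v^{-1}\daleth\triangle\vartheta\big).
\]
Here $\mathcal G_0$ is affine in $v$, $\mathcal G_1$ is affine in $\partial\zeta$, and $\mathcal G_2$ is at most quadratic in $\partial\zeta$. Their coefficients are smooth in $f$, and $O_*(1)$ in $(s,y)$ for bounded $f$. For $|x|\le1$ the system is independent of $s$ and $f=0$ solves it. For $|x|\ge1$, the right hand sides at $f=0$ are $O_*(\ell^{1/2}\jy^{-\varkappa})$.

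Let $\partial_sf=Lf$ be the linearization of \eqref{pert} at $f=0$ in the case $\chi\equiv1$. Let $X^m_\sigma$ be the closure of $C_c^\infty(\R^3)$ in the norm
\[
\|f\|_{m,\sigma}^2=\sum_{j\le m}\int|\partial^jf|^2\jy^{-3-2\sigma}dy .
\]

\subsection{Energy estimates}
Let $\mathbf V=y+u_p=V(z)y/z$. The matrix $\nabla\mathbf V$ is symmetric, with eigenvalues $V'$ and $V/z$. Recall that $V>0$ for $z>0$ and $V'(0)>0$. Choose a smooth function $\psi(z)$ which vanishes near $0$, equals $z^{-1}-z^{-3/2}$ for large $z$, and satisfies $\psi<\min\{V'/V,1/z\}$ for all $z>0$. This is possible since $V'$ and $V/z$ are $1+O(z^{-r})$. Then $\phi=\exp\int_0^z\psi$ satisfies $\phi\asymp\jy$ and $\phi=O_*(\jy)$, and
\begin{equation}\label{rep}
\nabla\mathbf V-\frac{\mathbf V\cdot\nabla\phi}{\phi}\,\mathbb I_3\ge c_0\jy^{-1/2}\,\mathbb I_3\qquad\text{for some }c_0>0 .
\end{equation}
With $W=\phi^{2m}\jy^{-3-2\sigma}$, set
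\[
\mathcal E_m=\int W|\nabla^mf|^2\,dy+\|f\|_{0,\sigma}^2\asymp\|f\|_{m,\sigma}^2 .
\]

\begin{lemma}\label{Lenergy}
There is $m_0\ge6$ such that the following holds for $m\ge m_0$.
\begin{enumerate}
\item Let $0<\sigma\le\varkappa/(m+2)$. If a solution of \eqref{pert} is in the Schwartz class, and $\mathfrak s=|f|_\infty+\|f\|_{m,\sigma}+\ell^{1/2}$ is sufficiently small, then
\begin{equation}\label{en}
\frac d{ds}\mathcal E_m\le-\sigma\mathcal E_m+C\|f\|^2_{0,\sigma+1/2}+C\ell .
\end{equation}
\item Let $0<\sigma\le1$. Solutions of $\partial_sf=Lf$ in $C^1([0,\infty);X_\sigma^{m+2})$ satisfy \eqref{en} without the last term.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1). The same computation proves (2), with the nonlinear terms and the terms containing $\ell$ absent. We denote by $K$ constants which are independent of $m$ and $\sigma$. Put $\|f\|=\|f\|_{m,\sigma}$ and
\[
\mathsf D=\int W\K\jy^2|\nabla^{m+1}\zeta|^2\,dy,\qquad \mathsf I=\int W\jy^{-1/2}|\nabla^mf|^2\,dy .
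\]
Call a term \emph{admissible} if, for every $\tau>0$, it is bounded by
\[
\tau(\mathsf D+\mathsf I)+C_\tau\big(\|f\|^2_{m-1,\sigma+1/2}+\mathfrak s\|f\|^2+\ell^{1/2}\|f\|\big).
\]

\textbf{Step 1:} Admissible terms. All integrals in this step are taken with respect to $\jy^{-3-2\sigma}dy$. One integration by parts gives
\[
\int\K|\partial^m\zeta|^2\le\tau\mathsf D+C_\tau\int\K|\partial^{m-1}\zeta|^2 .
\]
So $\int\K|\partial^i\zeta|^2$ is admissible for $i\le m$, by \eqref{wts}. Lemma \ref{Sob} gives $\K|\partial f|^2\le C\mathfrak s^2$. Using Young's inequality and \eqref{wts}, we see that the integrals of the following are admissible:
\begin{equation}\label{adm}
\begin{aligned}
&(\omega+\K)|\partial^i\zeta|\,|\partial^jf|&&(i,j\le m),\\
&(\omega+\K+\K|\partial f|)\,|\partial^m\zeta|\,|\partial^{m+1}\zeta|,\\
&\jy^{-1}|\partial^mf|\,|\partial^jf|&&(j<m),\\
&\ell^{1/2}\jy^{-\varkappa}|\partial^mf|\,(1+|\partial^jf|)&&(j\le m).
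\end{aligned}
\end{equation}
By Lemma \ref{Sob}, so is the integral of
\begin{equation}\label{adm2}
\jy^{-\varkappa}|\partial^mf|\,|\partial^{j_1}f|\cdots|\partial^{j_i}f|\qquad\Big(2\le i\le m+2,\ \ \max_lj_l\le m,\ \ \sum_lj_l\le m+2\Big).
\end{equation}

\textbf{Step 2:} The highest order. Apply $\nabla^m$ to \eqref{pert}, multiply by $W\nabla^mf$ and integrate. We list the contributions to $\frac12\frac d{ds}\int W|\nabla^mf|^2$.

The transport field is $\mathbf V+(\bar u-u_p)+\bar cv$. After an integration by parts, its last two parts give terms of the types $\eqref{adm}_4$ and \eqref{adm2}. Up to terms of the type $\eqref{adm}_3$, the part $\mathbf V$ gives
\[
\frac12\int\dv(W\mathbf V)|\nabla^mf|^2-m\sum_{i,j}\int W\,\partial_{y_i}\mathbf V^j\ \partial_{y_i}\nabla^{m-1}f\cdot\partial_{y_j}\nabla^{m-1}f .
\]
Now $\frac12\dv(W\mathbf V)/W\le m\mathbf V\cdot\nabla\phi/\phi-\sigma+K\jy^{-1}$. By \eqref{rep}, the expression above is at most
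\[
-\sigma\int W|\nabla^mf|^2-(c_0m-K)\mathsf I .
\]

In the diffusion term we integrate by parts once. Since $\alpha+\beta>0$ and $e^{\nu\vartheta-q}\ge\frac12$, it gives at most $-d_0\mathsf D$, where $d_0=\frac12\min\{\alpha,\daleth/c_v\}$. The remainders have the types $\eqref{adm}_{1,2}$ and \eqref{adm2}.

In the term $\bar ce^\vartheta\nabla^m\nabla q$ we move one derivative onto $\nabla^mv$. Up to the types $\eqref{adm}_1$ and \eqref{adm2}, this term and $\bar c\dv v$ give at most
\[
K\int W\bar c\,|\nabla^{m+1}v|\,|\nabla^mq|\le\frac{d_0}2\mathsf D+K\int W\frac{\omega^2}{\K}|\nabla^mq|^2\le\frac{d_0}2\mathsf D+K\mathsf I+C\mathfrak s\|f\|^2 .
\]

Finally, expand the right hand sides of \eqref{pert} at $f=0$. They contain no derivative of $q$. They give only terms of the types $\eqref{adm}_{1,2,4}$ and \eqref{adm2}.

Choose $m_0$ so that $c_0m_0\ge2K+1$, and then choose $\tau$ small. We obtain
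\[
\frac12\frac d{ds}\int W|\nabla^mf|^2\le-\sigma\int W|\nabla^mf|^2+C\big(\|f\|^2_{m-1,\sigma+1/2}+\mathfrak s\|f\|^2+\ell^{1/2}\|f\|\big).
\]

\textbf{Step 3:} The lowest order. In the estimate for $\frac12\frac d{ds}\|f\|_{0,\sigma}^2$, the field $y$ gives $-\sigma\|f\|^2_{0,\sigma}$, up to an error bounded by $C\|f\|^2_{0,\sigma+1/2}$. All other terms contain at most two derivatives and a factor $\omega$ or $\K$. By \eqref{wts} and Lemma \ref{Sob}, they are bounded by the same error as in Step 2. We add the two estimates and use
\[
\|f\|_{m-1,\sigma+1/2}\le\tau\|f\|+C_\tau\|f\|_{0,\sigma+1/2}
\]
from Lemma \ref{Sob}. For small $\tau$ and $\mathfrak s$, this gives \eqref{en}.
\end{proof}

From now on we fix $m=m_0+2$, $\sigma=\varkappa/(m+2)$ and $X=X^{m-2}_\sigma$. Write \eqref{pert} as $\partial_sf=Lf+\mathcal N$. Each term of $\mathcal N$ is either at least quadratic in $f$ with a factor $O_*(\jy^{-\varkappa})$, or has a factor $O_*(\ell^{1/2}\jy^{-\varkappa})$. So, for $\mathfrak s\le1$, Lemma \ref{Sob} gives
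\begin{equation}\label{N}
\|\mathcal N\|_X\le C\big(\|f\|_{m,\sigma}^2+\ell^{1/2}\big),\qquad |(\partial_s+y\cdot\nabla)f|_\infty\le C\big(\|f\|_{m,\sigma}+\ell^{1/2}\big).
\end{equation}

\subsection{The linearized problem}

\begin{lemma}\label{Llin}
The operator $L$ generates a strongly continuous semigroup on $X$. There are $\eta\in(0,\sigma/4]$ and a bounded projection $\mathbb P$ of finite rank, commuting with $e^{sL}$, such that
\[
\|e^{sL}(1-\mathbb P)\|_{X\to X}\le Ce^{-2\eta s},
\]
and the eigenvalues of $L$ on $\mathbb PX$ have non-negative real parts.
\end{lemma}

\begin{proof}
For $\tau>0$, the operator $L+\tau\jy^2\triangle$ is uniformly parabolic, with bounded smooth coefficients, in the metric $dy^2/\jy^2$. The estimate of Lemma \ref{Lenergy}(2) holds for it at every order $j\ge m_0$, uniformly for small $\tau$. Letting $\tau\to0$, we obtain solutions of $\partial_sf=Lf$ in all $X^j_\sigma$ for data in $C_c^\infty$. By density they define a strongly continuous semigroup on $X$. Since $L:X^m_\sigma\to X$ is bounded, the domain of the generator contains $X^m_\sigma$.

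Next, test $\partial_sf=Lf$ with $\jy^{-4-2\sigma}f$, and integrate by parts in the diffusion term and in the term with $\nabla q$. As $\omega\asymp\K$ is bounded, the diffusion absorbs all terms containing $\nabla\zeta$. This gives
\[
\|e^{sL}f\|_{0,\sigma+1/2}\le e^{Cs}\|f\|_{0,\sigma+1/2}.
\]
Give $X$ the Hilbert norm $\mathcal E_{m-2}^{1/2}$. Lemma \ref{Lenergy}(2) then yields
\[
\|e^Lf\|_X^2\le e^{-\sigma}\|f\|_X^2+C\|f\|^2_{0,\sigma+1/2}.
\]
The embedding $X\subset X^0_{\sigma+1/2}$ is compact. Hence $e^L$ has norm less than one on a closed subspace of finite codimension. So it lies at distance less than one from an operator of finite rank, and Lemma \ref{QC} applies.
\end{proof}

\subsection{Selection of the initial data}
Choose a Euclidean norm $|\cdot|$ on $\mathbb PX$ such that $\langle L\mathsf x,\mathsf x\rangle\ge-\frac\eta2|\mathsf x|^2$. Since $C_c^\infty$ is dense in $X$, there is a linear map $\mathbb J:\mathbb PX\to C_c^\infty$ with $\mathbb P\mathbb J=1$. We consider the data
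\[
f(s_0)=\mathbb J\mathsf x,\qquad |\mathsf x|\le e^{-\eta s_0}.
\]
The corresponding $(\rho_0,u_0,\theta_0)$ is smooth, constant outside a ball, and has positive density and temperature. Lemma \ref{LWP} gives a local solution, for which $f(s)$ is in the Schwartz class.

\begin{lemma}\label{Lglobal}
If $s_0$ is large, then for some $\mathsf x$ the solution exists for all $s\ge s_0$, and
\begin{equation}\label{decay}
\|f(s)\|_{m,\sigma}\le Ce^{-\eta s},\qquad |f(s)|_\infty\le Ce^{-\eta s_0}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that \eqref{decay} holds as long as $|\mathbb Pf(s)|\le e^{-\eta s}$. Assume on such an interval that $\|f\|_{m,\sigma}\le K_1e^{-\eta s}$ and $|f|_\infty\le e^{-\eta s_0/2}$, where $K_1$ is to be chosen. For large $s_0$ the quantity $\mathfrak s$ is small. By \eqref{N},
\[
\|\mathcal N\|_X\le C(K_1^2+1)e^{-2\eta s}.
\]
Duhamel's formula and Lemma \ref{Llin} give
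\[
\|f(s)\|_X\le Ce^{-\eta s}+C(K_1^2+1)\,s\,e^{-2\eta s}\le2Ce^{-\eta s},
\]
if $s_0$ is large in terms of $K_1$. Insert this into \eqref{en}. Since $2\eta\le\sigma/2$, we get $\|f(s)\|_{m,\sigma}\le C_1e^{-\eta s}$, with $C_1$ independent of $K_1$. We take $K_1=2C_1$. Integrating the second bound in \eqref{N} along the curves $y=e^sy_0$ gives $|f|_\infty\le Ce^{-\eta s_0}$. Both assumptions are thus improved.

By Lemma \ref{Sob}, $\nabla f$ and $\nabla^2f$ are bounded too. So, by Lemma \ref{LWP}, the solution can be continued as long as $|\mathbb Pf|\le e^{-\eta s}$.

\textbf{Step 2.} Let $\mathsf y(s)=e^{\eta s}\mathbb Pf(s)$, so that $\mathsf y'=(L+\eta)\mathsf y+e^{\eta s}\mathbb P\mathcal N$. At the first time when $|\mathsf y|=1$, we have
\[
\frac d{ds}|\mathsf y|^2\ge\eta-Ce^{-\eta s}>0 .
\]
Suppose that this time is finite for every $\mathsf x$. By transversality it depends continuously on $\mathsf x$, and it equals $s_0$ when $|\mathsf x|=e^{-\eta s_0}$. The map from $\mathsf y(s_0)$ to the value of $\mathsf y$ at that time is then a retraction of the closed unit ball onto its boundary. This contradicts Brouwer's theorem. So $|\mathsf y|<1$ for all $s\ge s_0$ for some $\mathsf x$. (If $\mathbb P=0$, Step 1 alone suffices.)
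\end{proof}

\begin{remark}
No symmetry was used in this section. The same proof works for the data $f(s_0)=f_1+\mathbb J(\mathsf x-\mathbb Pf_1)$, where $f_1\in C_c^\infty$ is arbitrary with $\|f_1\|_{m,\sigma}+|f_1|_\infty\le e^{-\eta s_0}$. Thus every small perturbation, radial or not, can be corrected in a fixed finite dimensional space so that the implosion persists.
\end{remark}

\subsection{The limit to far field vacuum and the proof of Theorem \ref{th2}}
Let $T=e^{-rs_0}/r$, with $s_0$ so large that all functions $\mathbb J\mathsf x$ are supported in $|x|\le1$ at $s=s_0$. If $\varsigma=0$, then $\rho_\infty=\theta_\infty=1$, and we take the solution of Lemma \ref{Lglobal}.

If $\varsigma>0$, let $(\mathsf x_n,f_n)$ be given by Lemma \ref{Lglobal} for each $n$. The time $s_0$ and the bounds \eqref{decay} do not depend on $n$. By \eqref{pert}, $\partial_sf_n$ is bounded in $X^{m-2}_\sigma$, and $m\ge8$. Along a subsequence, $\mathsf x_n$ therefore converges, and $f_n$ converges locally uniformly together with its spatial derivatives up to order two. By \eqref{pert}, $\partial_sf_n$ converges as well. The limit is a classical solution with $\rho_\infty=\jx^{-\varsigma}$. It has smooth data of the required form and satisfies \eqref{decay}.

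In both cases, the bound on $|f|_\infty$ and the definition of $(\bar\rho,\bar u,\bar\theta)$ give (1). By \eqref{decay} and Lemma \ref{Sob}, $|f(s,y)|\le C\jy^\sigma e^{-\eta s}$, which gives (2). Finally, (3) follows from (1) and $S=c_v\ln\theta-\ln\rho$, since $c_v(\gamma-1)=1$. This completes the proof of Theorem \ref{th2}.\qed

\section*{Appendix: some basic lemmas}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}

The first lemma is the Briot--Bouquet theorem for systems. It follows from the method of majorants, since the matrices $(j-\partial_Y\mathcal F)^{-1}$, $j\ge1$, are uniformly bounded.

\begin{lemma}\label{BB}
Let $\mathcal F(t,Y)$ be analytic near $(0,Y_0)$, with $\mathcal F(0,Y_0)=0$. Suppose that no eigenvalue of $\partial_Y\mathcal F(0,Y_0)$ is a positive integer. Then $tY'=\mathcal F(t,Y)$ has a unique analytic solution with $Y(0)=Y_0$. It depends analytically on any parameters on which $\mathcal F$ and $Y_0$ depend analytically.
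\end{lemma}

\begin{lemma}[\cite{Mi}]\label{PM}
Let $(X_1,X_2)$ be continuous on a closed rectangle. Suppose that $X_1\ge0$ on one vertical side and $X_1\le0$ on the other, and that the same holds for $X_2$ on the horizontal sides. Then $(X_1,X_2)$ has a zero.
\end{lemma}

The next lemma follows by rescaling the Sobolev and Rellich theorems on dyadic annuli. In (2), at most one factor has order greater than $m-2$, and the others are estimated by (1).

\begin{lemma}\label{Sob}
Let $m\ge6$ and $\sigma>0$.
\begin{enumerate}
\item $|\partial^jf(y)|\le C\jy^\sigma\|f\|_{m,\sigma}$ for $j\le m-2$.
\item If $i\sigma\le\varkappa$, $\max_lj_l\le m$ and $j_1+\dots+j_i\le m+2$, then
\[
\big\|\jy^{-\varkappa}|\partial^{j_1}f|\cdots|\partial^{j_i}f|\big\|_{0,\sigma}\le C\|f\|_{m,\sigma}^i .
\]
\item The embedding $X^m_\sigma\subset X^{m-1}_{\sigma+1/2}$ is compact. Hence, for every $\tau>0$,
\[
\|f\|_{m-1,\sigma+1/2}\le\tau\|f\|_{m,\sigma}+C_\tau\|f\|_{0,\sigma+1/2}.
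\]
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Section V.3]{EN}}]\label{QC}
Let $e^{sL}$ be a strongly continuous semigroup on a Banach space, with $\|e^L-K_0\|<1$ for some compact operator $K_0$. Then the spectrum of $L$ in $\{\operatorname{Re}\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. The semigroup decays exponentially on the complementary spectral subspace.
\end{lemma}

The last lemma is the classical $H^m$ theory for symmetric hyperbolic-parabolic systems \cite{Ka,MN}. Polynomial weights are propagated by the same energy estimates.

\begin{lemma}\label{LWP}
Let $(\rho_0,u_0,\theta_0)$ differ from a constant state by a Schwartz function, with $\inf\rho_0>0$ and $\inf\theta_0>0$. Then \eqref{cns} has a unique smooth solution in the same class on a maximal time interval, and it depends continuously on the data. The solution can be continued as long as $|1/\rho|_\infty+|1/\theta|_\infty+\|(\rho,u,\theta)\|_{C^2}$ remains bounded.
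\end{lemma}

\end{document}
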